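\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{deff}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Ric}{Ric}

\title{Deep Wells and Positive Ricci Curvature in Dimension Five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed simply connected spin five-manifold carries a metric of positive Ricci curvature, and we extend this to all closed simply connected spin$^c$ five-manifolds. In particular, positive Ricci curvature places no restriction on the second homology of a simply connected spin five-manifold. The metrics are built on open books whose pages have a circle action. In order to create torsion, we lower some of the fixed points to the bottom of a deep well in the orbit space. This makes a two-sphere in a prescribed homology class thin enough for surgery.
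\end{abstract}

\maketitle

\section{Introduction}

Surgery is the usual way to pass from a few positively curved manifolds to many. For scalar curvature it is very effective: Gromov and Lawson \cite{GL} used it to show that every closed simply connected five-manifold has a metric of positive scalar curvature. For Ricci curvature, the known surgery theorems require the sphere to be very small compared with its tubular neighborhood. This is hard to arrange, and the following question has remained open; see \cite[Question 1.2]{RT}.

\begin{question}\label{quest}
Which closed simply connected five-manifolds admit a metric of positive Ricci curvature? In particular, does every spin one?
\end{question}

First, let us recall what is known. Smale \cite{Sm} showed that a closed simply connected spin five-manifold is determined by its second homology. The groups that occur are $\bZ^r\oplus G\oplus G$, where $G$ is any finite abelian group. Sha and Yang \cite{SY} constructed metrics of positive Ricci curvature when $G=0$. Spin examples with torsion have come from Sasakian geometry, beginning with Boyer and Galicki \cite{BG}. Koll\'ar \cite{Ko} proved that the torsion of a simply connected positive Sasakian five-manifold must be one of
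\[
(\bZ/m)^2,\quad (\bZ/5)^4,\quad (\bZ/4)^4,\quad (\bZ/3)^4,\quad (\bZ/3)^6,\quad (\bZ/3)^8,\quad (\bZ/2)^{2n}.
\]
Moreover, as recorded in \cite{RT}, the known spin examples with torsion have $b_2\leq 8$.

The closest result to ours is due to Reiser and Tripaldi \cite{RT}. They proved that every closed simply connected spin five-manifold has a metric and a function $f$ with $\Ric+\nabla^2f>0$. In general the weight cannot be removed, since Li \cite{Li} has found weighted metrics of this kind on homotopy spheres that have no metric of nonnegative Ricci curvature. We show that in dimension five no weight is needed.

\begin{mainthm}\label{thmA}
Every closed simply connected spin five-manifold admits a Riemannian metric of positive Ricci curvature.
\end{mainthm}

This settles the spin case of Question \ref{quest}. For example, it applies when the second homology is $(\bZ/7)^4$ or $\bZ^9\oplus(\bZ/2)^2$. Changing one piece of the construction gives a larger class, which contains every closed simply connected contact five-manifold.

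\begin{mainthm}\label{thmB}
Every closed simply connected spin$^c$ five-manifold admits a Riemannian metric of positive Ricci curvature.
\end{mainthm}

We do not treat the five-manifolds that are not spin$^c$, so that part of Question \ref{quest} is left open.

The main tool is a well. Sweeney \cite{Sw} refined the Gromov--Lawson bending argument in order to attach wells and tunnels with an arbitrarily small loss of scalar curvature. His wells are generated by a plane curve with a long, almost cylindrical segment, and the length of that segment is a free parameter on which the curvature bound does not depend. Our well has a similar freedom for Ricci curvature. The flaring mouth of a well has negative Ricci curvature, so ours has only the convex part. We place it in the three-dimensional orbit space of a circle action on a four-manifold.

The length of the circle orbits can be taken to be a superharmonic function on the orbit space. Such a function can grow linearly along the almost cylindrical part of a well. Therefore, in a deep enough well, the circles become much longer than the cross-sectional two-sphere, and this sphere is thin in the sense of Sha and Yang. Its homology class records which fixed points lie at the bottom of the well. Only one well fits in the orbit space at a time. However, the fifth dimension lets us open and close different wells one after another, and so we can perform surgery on several spheres whose classes are prescribed multiples of generators.

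The paper is organized in the following way. Section \ref{bg} collects the results that we quote and some curvature computations. In Section \ref{wells} we prove the main technical result, Proposition \ref{propW} (Constructing Wells). In Section \ref{books} we turn its output into a closed five-manifold of positive Ricci curvature. Finally, in Section \ref{homology} we identify this manifold and prove Theorems \ref{thmA} and \ref{thmB}.

\section{Acknowledgements}
Wells of arbitrary depth also appear in \cite{Sw}. Reiser and Tripaldi \cite{RT} also create torsion by surgery on two-spheres. The idea of combining a collapsed circle with Ricci-flat caps goes back to Sha and Yang \cite{SY} and Anderson \cite{An}. Lemma \ref{round} is a standard deformation in the spirit of Gao and Yau \cite{GY}. Open books on simply connected five-manifolds were studied by A'Campo \cite{AC}.

\section{Background}\label{bg}

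We write $g_{rd}$ for the unit round metric on $\bS^2$. Second fundamental forms are taken with respect to the outward normal $\nu$, so that a Euclidean ball has positive second fundamental form. We fix a smooth function $\chi$ with $\chi=1$ on $(-\infty,1]$, $\chi'<0$ on $(1,2)$, and $\chi=0$ on $[2,\infty)$.

We will often use the following fact. A symmetric form with diagonal blocks bounded below by $c_1>0$ and $c_2>0$ is positive definite if its off-diagonal block has norm less than $\sqrt{c_1c_2}$.

\subsection{Five-manifolds}
On a closed simply connected five-manifold $M$ we regard $w_2$ as a homomorphism $H_2(M)\to\bZ/2$. The manifold is spin$^c$ exactly when $w_2$ vanishes on the torsion subgroup.

\begin{theorem}[\cite{Sm}, \cite{Ba}]\label{class}
A closed simply connected five-manifold is determined up to diffeomorphism by the isomorphism class of $(H_2(M),w_2)$. If $w_2$ vanishes on the torsion subgroup, then that subgroup has the form $G\oplus G$.
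\end{theorem}

\subsection{Gluing and surgery}

\begin{theorem}[\cite{Pe}; see also \cite{BWW}]\label{glue}
Suppose two compact manifolds with $\Ric>0$ are glued by an isometry of boundary components, and the sum of the two second fundamental forms is positive definite. Then the metric can be smoothed in an arbitrarily small neighborhood of the gluing hypersurface so that $\Ric>0$.
\end{theorem}

\begin{theorem}[\cite{SY}; see also \cite{Wr}]\label{surg}
Let $D_\rho$ be a ball of radius $\rho<\frac\pi2$ in the unit three-sphere. There is $\kappa(\rho)>0$ such that, for $0<\delta<\kappa(\rho)$, the manifold $D^3\times\bS^2$ has a metric with $\Ric>0$ which near the boundary agrees with $(\bS^2,\delta^2g_{rd})\times D_\rho$. Thus surgery on such a region preserves $\Ric>0$.
\end{theorem}

\subsection{Curvature computations}
Let $\alpha$ be a connection on a principal $\bR/2\pi\bZ$-bundle over $(Y,h)$, with curvature $\Omega$, and let $a>0$ be a function on $Y$. Let $e$ be a unit vertical vector and $Z$ a horizontal vector for $g=h+a^2\alpha^2$. Then
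\begin{equation}\label{KK}
\begin{split}
\Ric(Z,Z)&=\Ric_h(Z,Z)-a^{-1}\nabla^2a(Z,Z)-\tfrac12a^2|\Omega(Z,\cdot)|^2,\\
\Ric(e,e)&=-a^{-1}\Delta a+\tfrac14a^2|\Omega|^2,\\
|\Ric(e,Z)|&=\tfrac12a^{-2}|\operatorname{div}(a^3\Omega)(Z)|.
\end{split}
\end{equation}
For a function $f$ on $Y$, the horizontal part of its $g$-Hessian is its $h$-Hessian, and
\begin{equation}\label{KKH}
\nabla^2f(e,e)=a^{-1}\langle\nabla a,\nabla f\rangle,\qquad |\nabla^2f(e,Z)|=\tfrac12a|\Omega(\nabla f,Z)|.
\end{equation}
The metric $dt^2+a(t)^2d\theta^2+b(t)^2g_{rd}$ has Ricci eigenvalues
\begin{equation}\label{ode}
-\frac{a''}{a}-\frac{2b''}{b},\qquad -\frac{(b^2a')'}{ab^2},\qquad \frac{1-b'^2}{b^2}-\frac{b''}{b}-\frac{a'b'}{ab}
\end{equation}
in the directions of $t$, $\theta$ and $\bS^2$, respectively.

\begin{lemma}\label{conf}
Let $g$ be a metric with $\Ric\geq0$ on a compact $n$-manifold. Suppose $\psi$ vanishes on the boundary, $\nabla^2\psi\leq0$ and $\Delta\psi<0$. Then $e^{2\mu\psi}g$ has $\Ric>0$ for small $\mu>0$. The boundary metric is unchanged, and the second fundamental form changes by $O(\mu)$.
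\end{lemma}
\begin{proof}
The derivative of $\Ric$ at $\mu=0$ is $-(n-2)\nabla^2\psi-(\Delta\psi)g>0$.
\end{proof}

\begin{lemma}\label{round}
Let $h$ be a metric with $\Ric>0$ near a point $p$ of a three-manifold. For small $\delta$ there is a metric $h_\delta$ with $\Ric>0$ that equals $h$ outside $B(p,\delta)$ and has constant curvature $1$ on $B(p,\delta e^{-1/\delta})$. It depends smoothly on $(h,p,\delta)$, and $h_\delta\to h$ in $C^1$ as $\delta\to0$. The smallness required of $\delta$ depends only on positive lower bounds for $\Ric$ and the injectivity radius, and on bounds for the curvature and its derivatives.
\end{lemma}
\begin{proof}
Use normal coordinates at $p$, with radial coordinate $r$. Let $h^p$ be the metric of constant curvature $1$ with the same normal coordinates, so $h^p-h=O(r^2)$. Put $\omega=\chi(2+\delta\log(r/\delta))$ and $h_\delta=h+\omega(h^p-h)$. Since $|r\omega'|+|r^2\omega''|=O(\delta)$, we have $h_\delta-h=O(\delta)$ in $C^1$ and
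\[
\Ric(h_\delta)=(1-\omega)\Ric(h)+\omega\Ric(h^p)+O(\delta).\qedhere
\]
\end{proof}

\subsection{Caps}
Let $\alpha_0$ be the standard connection on the Hopf bundle $\bS^3\to\bS^2$. Its curvature is $\pm\frac12$ times the area form. Let $E$ be the associated disc bundle over $\bS^2$.

\begin{lemma}\label{caps}
If $a/b>0$ is small, then each of $D^4$ and $E$ has a $U(2)$-invariant Ricci-flat metric, depending smoothly on $(a,b)$, with the following properties.
\begin{enumerate}
\item The boundary metric is $b^2g_{rd}+a^2\alpha_0^2$.
\item The horizontal principal curvatures are $(1+o(1))/b$ as $a/b\to0$, and the vertical one is at least $a/(4b^2)$.
\item There is a function $\psi$ as in Lemma \ref{conf}.
\end{enumerate}
\end{lemma}
\begin{proof}
We truncate two known Ricci-flat metrics of the form $d\varrho^2+b^2g_{rd}+a^2\alpha_0^2$. On $\bR^4$ we take the Taub--NUT metric \cite{Ha}:
\[
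U=1+\frac{m}{2r},\qquad d\varrho=U^{1/2}dr,\qquad b=rU^{1/2},\qquad a=mU^{-1/2}.
\]
Differentiating in $\varrho$ gives $b'=1-a/(4b)$ and $a'/a=a/(4b^2)$. On the open disc bundle we take the Taub--bolt metric \cite{Pa}, where $r\geq2m$ and
\[
U=\frac{(r-2m)(r-m/2)}{r^2-m^2},\qquad d\varrho=U^{-1/2}dr,\qquad b^2=r^2-m^2,\qquad a=4mU^{1/2}.
\]
As $r/m\to\infty$ we have $b'\to1$ and $a'/a=(\frac5{16}+o(1))\,a/b^2$.

In both cases $a/b$ eventually decreases to $0$. Hence $m$ and the truncation radius $\varrho_0$ can be chosen to match given boundary values. In both cases $a$ and $b$ increase with the distance $\varrho$ from the center or the zero section. Therefore $\psi=\varrho_0^2-\varrho^2$ has the required properties.
\end{proof}

\section{Wells and Pages}\label{wells}

In this section we build the four-dimensional pages of our open books.

\begin{deff}
A \emph{page} is a compact connected four-manifold $X$, cut along closed hypersurfaces called \emph{seams} into finitely many disjoint \emph{caps} and a connected piece $X_0\supset\partial X$. Each piece has a metric with $\Ric>0$. Along each seam the induced metrics agree, and the sum of the second fundamental forms is positive definite. The boundary $\partial X$ has positive definite second fundamental form.

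A \emph{lapse} on a page is a positive continuous function $N$, smooth on each piece and equal to $1$ on $\partial X$, such that
\[
N\Ric-\nabla^2N>0,\qquad \Delta N\leq0,
\]
and the sum of the two outward normal derivatives is nonnegative along each seam.
\end{deff}

Let $\cP$ be a finite set with a distinguished element $p_0$ and signs $\sigma_p=\pm1$. A subset is \emph{neutral} if its signs add up to zero. Assume that $\cP$ is neutral. Let $\pi$ be a permutation of $\cP$ that preserves the signs and fixes $p_0$. Let $I_0,\dots,I_l$ be neutral subsets containing $p_0$.

\begin{prop}[Constructing Wells]\label{propW}
There is a smooth family of pages $(X,g_s)$, $s\in\bR$, and a diffeomorphism $\varphi$ of $X$ that permutes the pieces and is the identity on $\partial X$, with $g_{s+1}=\varphi^*g_s$. The following properties are satisfied.
\begin{enumerate}
\item $X$ has a circle action commuting with $\varphi$, whose orbit space is a three-ball. The action is free except for one fixed point in each cap. The fixed points are labeled by $\cP$ and are permuted by $\varphi$ according to $\pi$. The Chern number over a small sphere around $p$ is $\sigma_p$.
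\item $\partial X=\bS^1\times\bS^2$ has the metric $q^2d\theta^2+g_{rd}$, with $q$ independent of $s$.
\item There are $0<s_0<\dots<s_l<1$ such that $g_s$ is constant in $s$ near each $s_j$. There are lapses $N_j$ on $(X,g_{s_j})$ and a number $\ell>0$ with
\[
4\ell\sum_j\max_{\partial X}|\partial_\nu N_j|<1.
\]
\item For each $j$ there is a sphere $S_j\subset X_0$, which is a section of the action over a sphere enclosing exactly the points of $I_j$. The sphere $\{0\}\times S_j$ has a neighborhood $U_j$ with compact closure in $(-\ell,\ell)\times\operatorname{int}X_0$, such that $G_j=N_j^2dz^2+g_{s_j}$ has $\Ric>0$ on $\overline U_j$. Surgery on this sphere, with its $z$-translates as parallel copies, can be carried out inside $U_j$ preserving $\Ric>0$.
\end{enumerate}
Properties (2)--(4) still hold if the cap at $p_0$ is replaced by $E$.
\end{prop}

The proof has six steps. First, we define the orbit space and the length of the orbits in terms of a curve. Second, we insert fixed points. Third, we lower the points of $I_j$ into a well. Fourth, we find a thin sphere there. Fifth, we construct the lapse. Sixth, we truncate the manifolds so that their boundaries agree. The caps are kept Ricci-flat until the last step.

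\subsection{An orbit space defined by a curve}
Let $t$ be the radial coordinate on $\bR^3$, and put $\gamma(x)=\frac12+\frac1{2(1+x)}$. For parameters $0<c\leq\frac12$ and $1\leq K\leq T$, define $b$ by $b(0)=0$ and
\[
b'(t)=\chi(2t)\cos t+\big(1-\chi(2t)\big)\,c\,\gamma(t/T).
\]
Then $b=\sin t$ for $t\leq\frac12$, and $b'=c\gamma(t/T)\in(\frac c2,c]$ for $t\geq1$. Since $\cos1>\frac12$, we have $0<b'<1$ and $b''<0$ for $t>0$. Thus
\[
h=dt^2+b^2g_{rd}
\]
has $\Ric>0$. It is the metric of a convex hypersurface of revolution in $\bR^4$. For small $c$ this hypersurface is a well whose radius stays bounded over a length of order $1/c$.

Next, for $\eps>0$, define
\[
F=b^{-1/2}+\chi(t/K)+\chi(t/T),\qquad u=\int_{1/2}^tFb^{-2}\,dt,\qquad a=\eps+\eps^{5/2}u.
\]
We have $F>0$ and $\Delta u=F'/b^2<0$ for $t>0$. On $\{t\leq\frac12\}$, neither $h$ nor $u$ depends on $(c,K,T)$. Moreover, $u$ is bounded above by a constant depending only on a positive lower bound for $c$.

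\begin{lemma}\label{radial}
If $\eps$ is small, independently of $(c,K,T)$, then $h+a^2d\theta^2$ has $\Ric>0$ on $\{t\geq\frac12\}$.
\end{lemma}
\begin{proof}
Both $b^2a'=\eps^{5/2}F$ and $a'$ have negative derivative, so the first two expressions in \eqref{ode} are positive. For the third, note that $1-b'^2\geq\sin^2\frac12$, while $ba'/a\leq\eps^{3/2}F(\frac12)/b(\frac12)$.
\end{proof}

\subsection{Inserting the fixed points}
Consider a three-manifold with a metric $h$ and a function $u$. We call a boundary sphere a \emph{hole} if $u$ is constant on it, and $h$ is isometric near it to the exterior of a ball of radius $\rho<\frac\pi2$ in the unit three-sphere. A connection is \emph{standard} at a hole, with sign $\pm1$, if its curvature nearby is $\pm\frac12$ times the radial pullback of the area form of $g_{rd}$.

\begin{lemma}\label{drill}
Suppose $\Ric_h>0$ and $\Delta u<0$ near $p$. We can change $(h,u)$ in an arbitrarily small neighborhood of $p$ and delete a ball around $p$, so that the new boundary is a hole and both inequalities still hold.
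\end{lemma}
\begin{proof}
Replace $h$ by the metric $h_\delta$ of Lemma \ref{round}. For small $\delta$ we still have $\Delta u<0$. Choose $\rho$ with $4\rho<\delta e^{-1/\delta}$. Let $f(r)$ vanish for $r\geq3\rho$ and satisfy $(\sin^2r)f'=\chi(1+r/(3\rho))$. Then $\Delta f\leq0$, with strict inequality on $[\rho,2\rho]$. On $\{r\geq\rho\}$, replace $u$ by
\[
u-\chi(r/\rho)\big(u-u(p)\big)+\Lambda f
\]
with $\Lambda$ large.
\end{proof}

The proof chooses $\delta$ small, then $\rho$ small, then $\Lambda$ large, with locally uniform thresholds. Hence the choices can be made smoothly in families, and choices at the ends of a path can be extended along it.

\begin{lemma}\label{collapse}
Let $(Y,h,u,\alpha)$ range over a compact family, where $Y$ is compact, $\Ric_h>0$, $\Delta u<0$, and $\alpha$ is standard at the holes. For all small $\eps$, the metric $h+(\eps+\eps^{5/2}u)^2\alpha^2$ has $\Ric>0$. Furthermore, if a cap from Lemma \ref{caps} is glued in over a hole, then the sum of the second fundamental forms is positive definite.
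\end{lemma}
\begin{proof}
By \eqref{KK}, the horizontal block of $\Ric$ is $\Ric_h+O(\eps^{3/2})$. The vertical entry is at least a positive multiple of $\eps^{3/2}$, and the mixed entries are $O(\eps)$. So $\Ric>0$.

Over a hole the induced metric is $\sin^2\rho\,g_{rd}+a^2\alpha_0^2$. The second fundamental form is diagonal, because $\Omega(\partial_r,\cdot)=0$. Its horizontal entries are $-\cot\rho$ and its vertical entry is $O(\eps^{3/2})$. The cap contributes $(1+o(1))/\sin\rho$ and at least $a/(4\sin^2\rho)$, respectively. Both sums are positive for small $\eps$.
\end{proof}

\subsection{Lowering points into the well}
Place $p_0$ at the origin and delete a small ball around it; this is already a hole. Choose a smooth motion of the other points of $\cP$ in $\{0<t<4\}$, without collisions and away from that ball, which returns the set of points to itself and induces $\pi$. We require it to pass through positions $Z_0,\dots,Z_l$ such that, in $Z_j$, the points of $I_j$ lie in $\{t<\frac12\}$ and the others lie in $\{3<t<4\}$. Along this motion we take $(c,K,T)=(\frac12,1,1)$.

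At each $Z_j$ we interrupt the motion by an \emph{excursion}, in which $(c,K,T)$ varies and then returns. During an excursion everything in $\{t\leq\frac12\}$ is fixed, and each point $p\notin I_j$ is moved to $Tp$. On the shell $3\leq x\leq4$, where $x=t/T$, we work with
\[
\tilde h=T^{-2}h=dx^2+\tilde b^2g_{rd},\qquad w=T^{3/2}\big(u-u(3T)\big)=\int_3^x\tilde b^{-5/2}\,dx.
\]
Here $\tilde b=b(1)/T+c\int_{1/T}^x\gamma$. The pair $(\tilde h,w)$ does not depend on $K$. It depends smoothly on $(c,1/T)\in(0,\frac12]\times[0,1]$, and it satisfies $\Ric>0$ and $\Delta w<0$, also when $1/T=0$.

We apply Lemma \ref{drill} to $(\tilde h,w)$ at the points of the shell, smoothly in $(c,1/T)$. This defines the modified $h$ and $u$ there. We also apply it at the points of $I_j\setminus\{p_0\}$, and then extend these choices along the motion.

Next we choose closed two-forms $\Omega$ that are standard at the holes, with signs $\sigma_p$. Along the motion, $\Omega$ is supported in $\{t<4\}$. During an excursion, it is the sum of a fixed form supported in $\{t<\frac12\}$ and a form supported in the open shell that depends smoothly on $(c,1/T)$. Such forms exist because $\cP$ and $I_j$ are neutral. They can be chosen smoothly because the conditions on $\Omega$ are convex.

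The perforated orbit spaces are simply connected. So $\Omega$ determines a circle bundle with connection $\alpha$, uniquely once we fix a flat trivialization over $\{t\geq4T\}$. We give it the metric
\[
g=h+a^2\alpha^2,\qquad a=\eps+\eps^{5/2}u,
\]
and glue in the caps of Lemma \ref{caps}. The caps are $U(2)$-invariant, so this requires no further choice. Note that all choices so far are independent of $\eps$.

Call the resulting noncompact manifold \emph{good} if $\Ric>0$ off the caps, the sums of second fundamental forms along the seams are positive definite, and $(a/b)'<0$ on $\{t\geq4T\}$. In every case $a/b\to0$ as $t\to\infty$.

\begin{lemma}\label{good}
There is $\eps>0$ for which the manifold is good
\begin{enumerate}
\item along the motion;
\item in each excursion, at $(\frac12,1,T)$ for all $T\geq1$;
\item in each excursion, for $(c,K)$ in any given compact subset of $(0,\frac12]\times[1,\infty)$ and all sufficiently large $T$.
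\end{enumerate}
\end{lemma}
\begin{proof}
For (1), apply Lemma \ref{collapse} on $\{t\leq4\}$ and Lemma \ref{radial} elsewhere. In an excursion, Lemma \ref{collapse} applies to the fixed region $\{t\leq\frac12\}$. Lemma \ref{radial} applies to the rest, apart from the shell. On the shell, the metric $T^{-2}g$ is $\tilde h+(a/T)^2\alpha^2$, and
\[
\frac aT=\tilde\eps+\tilde\eps^{\,5/2}\lambda w,\qquad \tilde\eps=\frac{a(3T)}T,\qquad \lambda=\Big(\frac{\eps}{a(3T)}\Big)^{5/2}.
\]
In case (2), for small $\eps$ we have $\lambda\in[\frac12,1]$ and $\tilde\eps\leq2\eps$. In case (3), with $\eps$ fixed, $\lambda$ stays in a compact subset of $(0,1]$ and $\tilde\eps\to0$ as $T\to\infty$. In both cases Lemma \ref{collapse} applies to the compact family $(\tilde h,\lambda w,\alpha)$.

Finally, on $\{t\geq4T\}$ we have $ba'/a\leq\eps^{3/2}b^{-3/2}$. This is less than $c/2<b'$ in cases (1) and (2) if $\eps$ is small, and in case (3) if $T$ is large.
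\end{proof}

From now on $\eps$ is fixed.

\subsection{Finding a thin sphere}\label{thin}
Take $c=\xi/K$. We will choose $\xi$ small, then $K$ large, and then $T$ large. Put $\tau=t/K$, $A(\tau)=a(K\tau)/K$ and $B(\tau)=b(K\tau)$. For $K\leq t\leq T$,
\begin{equation}\label{resc}
\begin{gathered}
K^{-2}g=d\tau^2+A^2d\theta^2+K^{-2}B^2g_{rd},\\
A'=\eps^{5/2}FB^{-2},\qquad \tfrac\xi2\leq B'\leq\xi,\qquad F\geq1.
\end{gathered}
\end{equation}
Let $\beta>0$ be the value of $b(1)$ at $c=0$. As $K\to\infty$ and $T/K\to\infty$, we have smooth convergence on $[1,2]$:
\[
B\to B_\infty=\beta+\xi\tau,\qquad A\to\eps^{5/2}\int_0^\tau\big(B_\infty^{-1/2}+\chi+1\big)B_\infty^{-2}\,d\tau.
\]
So $A$ stays bounded away from zero while the radius $B/K$ of the sphere tends to zero. This is the effect of the depth of the well.

We now make the radius constant on an interval. When $\xi=0$, the limit of $A$ has $A''<0$ on $(1,2)$. Hence $-A''/A$ has a positive lower bound on $J=[\frac54,\frac74]$, uniformly for small $\xi$ and large $K$ and $T/K$. Let $\omega$ be a cutoff function supported in the interior of $J$ and equal to $1$ on $J'=[\frac43,\frac53]$. Keeping $A$ fixed, deform $B$ through
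\begin{equation}\label{flat}
B-r\,\omega\cdot\big(B-B(\tfrac32)\big),\qquad 0\leq r\leq1.
\end{equation}
The first two derivatives of these functions are $O(\xi)$. So on $J$ the first two expressions in \eqref{ode} equal $-A''/A+O(\xi)$, and the third is $K^2/B^2+O(1)$. We fix $\xi$ so small that $\Ric>0$ throughout the deformation, for all large $K$ and $T/K$. From now on $B$ denotes the function at $r=1$, which is constant on $J'$.

On $[1,2]$, the Ricci curvature of $K^{-2}g$ has a positive lower bound independent of large $K$ and $T/K$. On $J$ we have just seen this. Off $J$ it follows from \eqref{ode}, \eqref{resc} and $\frac{dF}{d\tau}\leq-\frac12B^{-3/2}B'$.

\subsection{Constructing the lapse}
Theorem \ref{surg} needs curvature in the fifth direction which does not degenerate as the sphere shrinks. We obtain it from a lapse $N=1+\zeta f$ on $\{t\leq5T\}$, with $\zeta>0$ independent of $K$ and $T$.

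\medskip\noindent\emph{The region $t\leq T$.}
Define $f$, up to an additive constant, to be constant on $\{t\leq K\}$, caps included, and to satisfy
\[
AB^2f'=\chi(\tau)-1\qquad\text{for }1\leq\tau\leq T/K.
\]
In the metric $K^{-2}g$ we have $\Delta f=\chi'/(AB^2)\leq0$. In this paragraph $C$ is independent of $K$ and $T$. Since $A\geq1/C$ and $B\geq\tau/C$, the oscillation of $f$ is at most $C$. We claim that
\begin{equation}\label{hess}
\nabla^2f\leq C\Ric.
\end{equation}
On $[1,2]$ this holds because $\nabla^2f$ is bounded and $\Ric$ is bounded below. For $\tau\geq2$, the entries $f'A'/A$ and $f'B'/B$ of $\nabla^2f$ are negative. Also, \eqref{resc} gives $A'/A\leq C/B^2\leq CB'/B$. Therefore
\[
f''=\frac{1}{AB^2}\Big(\frac{A'}A+\frac{2B'}B\Big)\leq\frac{CB'}{AB^3},\qquad
\Ric(\partial_\tau,\partial_\tau)\geq-\frac{A''}A\geq\frac{2\eps^{5/2}B'}{AB^3}.
\]
This proves \eqref{hess}. We fix $\zeta\in(0,1)$ with $\zeta C\leq\frac12$.

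\medskip\noindent\emph{The region $T\leq t\leq5T$.}
Here we use the metric $T^{-2}g$, and constants may depend on $K$ but not on $T$. As $T\to\infty$, the perforated orbit space and the form $\Omega$ converge smoothly, and the limit has $\Ric>0$. The number $a(3T)$ stays between two positive constants. Moreover, $a-a(3T)=O(T^{-1})$ in $C^2$ and $-\Delta a\geq T^{-3/2}/C$. The orbits have length $2\pi a/T$. So by \eqref{KK}, the horizontal, vertical and mixed parts of $\Ric$ are, respectively,
\begin{equation}\label{blocks}
\geq 1/C,\qquad \geq T^{-3/2}/C,\qquad O(T^{-1}).
\end{equation}

On the perforated orbit space solve $\Delta v=-1$, with $v=0$ on $\{t=5T\}$ and $v=v_0$ on $\{t=T\}$ and on the holes. By the Hopf lemma we can choose the constant $v_0>0$, independent of large $T$, so that $\partial_\nu v\geq1$ on $\{t=T\}$ and on the holes. The functions $v$ are nonnegative and bounded in $C^2$.

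Put $f=\Lambda v/T$ on this region and extend it by constants over the caps. Choose the additive constant on $\{t\leq T\}$ so that $f$ is continuous. At $t=T$, the inner derivative of $f$ with respect to $x=t/T$ is $-T/(KAB^2)=O(T^{-1})$. So we can choose $\Lambda$, independent of $T$, for which the outer derivative is strictly smaller than the inner one.

By \eqref{KKH}, the horizontal part of $\nabla^2f$ is $O(T^{-1})$, and its vertical and mixed parts are $O(T^{-2})$. The Laplacian of $f$ on the four-manifold is $-\Lambda/T+O(T^{-2})$. Comparing with \eqref{blocks}, we see that for large $T$ the function $N=1+\zeta f$ satisfies $N\Ric-\nabla^2N>0$ and $\Delta N<0$ on this region, off the caps.

\medskip\noindent\emph{Smoothing.}
For large $T$, the function $f$ is nonnegative and bounded independently of $K$. By \eqref{hess}, $N\Ric-\nabla^2N\geq\frac12\Ric$ on $\{t\leq T\}$.

Near $t=T$, the function $N$ is the minimum of two smooth functions $N^\pm$ that satisfy $N^\pm\Ric-\nabla^2N^\pm>0$ and $\Delta N^\pm\leq0$. Indeed, the inner one extends by the same formula, and the outer one satisfies strict inequalities. Replace the minimum by
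\[
\tfrac12(N^++N^-)-\vartheta(N^+-N^-),
\]
where $\vartheta$ is smooth and convex, and equals $\frac12|y|$ outside a very small interval around $y=0$. The Hessian of this function is at most a convex combination of $\nabla^2N^\pm$, so the inequalities persist.

Thus $N$ will be a lapse once the caps have $\Ric>0$. On $\{t=5T\}$ we have $N=1$ and, in the metric $g$,
\begin{equation}\label{flux}
|\partial_\nu N|=O(T^{-2})\qquad\text{for fixed }K.
\end{equation}

\medskip\noindent\emph{The surgery.}
Over $\tau\in J'$, and with $\bar z=z/K\in(-\frac12,\frac12)$, we have
\[
K^{-2}(N^2dz^2+g)=\bar h+K^{-2}B(\tfrac32)^2g_{rd},\qquad \bar h=d\tau^2+A^2d\theta^2+N^2d\bar z^2.
\]
The Ricci tensor of $\bar h$ is diagonal. Its $\tau$ and $\theta$ entries are those of $\Ric-\nabla^2N/N$, and its $\bar z$ entry is $\zeta|\chi'|/(NAB^2)$. All three have positive lower bounds independent of $K$ and $T$. The functions $A$ and $N$ are bounded, together with all their derivatives, and are bounded away from zero, again independently of $K$ and $T$.

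By Lemma \ref{round}, we can therefore deform $\bar h$ near $(\tau,\theta,\bar z)=(\frac32,0,0)$, keeping $\Ric>0$, so that it contains a ball $D_\rho$ with $\rho$ independent of $K$ and $T$. We now fix $K$ so large that $B(\frac32)/K<\kappa(\rho)$. Then Theorem \ref{surg} applies to the sphere
\[
S_j=\{t=\tfrac32K,\ \theta=0\}
\]
for all large $T$. This sphere encloses exactly the points of $I_j$.

\subsection{Truncating the pages}
Each excursion follows the path
\[
(\tfrac12,1,1)\to(\tfrac12,1,T_1)\to(c,K,T_1)\to(c,K,T_2),
\]
then performs the deformation \eqref{flat}, pauses at a time $s_j$, and retraces its steps. By Lemma \ref{good} and Subsection \ref{thin}, all these manifolds are good if $T_2\geq T_1$ and $T_1$ is large. We parametrize the whole loop by $s\in\bR/\bZ$, so that it is stationary near the junctions.

Let $q$ be the value of $a/b$ at $t=5T_2$ for the parameters $(c,K,T_2)$. We claim that, for suitable $T_1$ and $T_2$, we have $a/b>q$ at $t=4T$ for every member of the loop. For fixed $(c,K)$, dominated convergence shows that there is $a_\infty>0$ with
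\[
T\cdot\frac ab(xT)\longrightarrow\frac{a_\infty}{c\int_0^x\gamma}\qquad\text{as }T\to\infty,\quad x=4,5.
\]
The limit is larger for $x=4$ than for $x=5$. So if $T_1$ is large, the claim holds on the last segment of the path, for every $T_2\geq T_1$. The other members of the loop form a compact family independent of $T_2$, and $q\to0$ as $T_2\to\infty$. This proves the claim. By \eqref{flux} we may also take $T_2$ so large that $4K\sum_j\max|\partial_\nu N_j|<1$, where $N_j$ is the lapse for the $j$th excursion.

Cut each manifold at the unique $t>4T$ where $a/b=q$, and rescale it so that $b=1$ on the boundary. At the times $s_j$ the cut is at $t=5T_2$. The boundary is strictly convex, because $a'>0$ and $b'>0$. Let $\ell$ be the rescaled value of the length $K$; the product $\ell\,|\partial_\nu N_j|$ is invariant under rescaling. Finally, apply Lemma \ref{conf} to the caps, with a single small $\mu$ for the whole compact loop.

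We now have a bundle of pages over the circle. Choose a circle-invariant lift of $\partial_s$ that is tangent to the seams, is the product field on the boundary, and is the product field near each $s_j$. Its flow gives the family $g_s$ and the diffeomorphism $\varphi$. The cap at $p_0$ was used only through Lemma \ref{caps}, so it may be either $D^4$ or $E$. This completes the proof of Proposition \ref{propW}. \qed

\section{Open books with positive Ricci curvature}\label{books}

Let $M_0$ be the open book with page $X$ and monodromy $\varphi$. That is, $M_0$ is the union of the mapping torus of $\varphi$ and $D^2\times\partial X$. Regard $S_j$ as a sphere in the page $s=s_j$. Let $M$ be the result of surgery on $S_0,\dots,S_l$.

\begin{prop}[Closing the Book]\label{propB}
The manifold $M$ admits a metric with $\Ric>0$.
\end{prop}
\begin{proof}
On each piece of $(X,g_s)$ solve $\Delta v_s=-1$, with $v_s=0$ on $\partial X$ and $v_s=v_0$ on the seams. By the Hopf lemma, for a large constant $v_0$ the sum of the outward normal derivatives is at least $1$ along every seam. For large $L$, put $s=z/L$ and $\chi_j(z)=\chi(|z-Ls_j|/\ell)$. Give the mapping torus the piecewise smooth metric
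\[
N^2dz^2+g_{z/L},\qquad N=1+L^{-3/2}v_{z/L}+\sum_j\chi_j\cdot(N_j-1).
\]
For large $L$ the supports of the $\chi_j$ are disjoint, and $g_{z/L}$ is constant in $z$ near each of them. Let $e=\partial_z/N$, and let $Z$ be a unit vector tangent to a page.

Near the support of $\chi_j$ the pages are totally geodesic. The Ricci tensor is then block diagonal, with blocks $-\Delta N/N$ and $\Ric-\nabla^2N/N$, whatever the dependence of $N$ on $z$. We have $\Delta N\leq-L^{-3/2}$ and
\[
N\Ric-\nabla^2N=(1-\chi_j)\Ric+\chi_j(N_j\Ric-\nabla^2N_j)+O(L^{-3/2})>0.
\]

Elsewhere, the pages have second fundamental form $\partial_zg/(2N)=O(L^{-1})$, and its $z$-derivative is $O(L^{-2})$. The Gauss, Codazzi and Riccati equations give
\begin{gather*}
\Ric(e,e)=L^{-3/2}+O(L^{-2}),\qquad \Ric(e,Z)=O(L^{-1}),\\
\Ric(Z,Z)=\Ric_{g_s}(Z,Z)+O(L^{-3/2}).
\end{gather*}
So $\Ric>0$ on every piece when $L$ is large.

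Next consider the hypersurface swept out by a seam or by $\partial X$. Its second fundamental form restricts to that of the seam or of $\partial X$ in the directions of the page. Its $(e,e)$ entry is $\partial_\nu N/N$, and its mixed entries are $O(L^{-1})$. Along a seam, the sum of the two $(e,e)$ entries is at least a positive multiple of $L^{-3/2}$. Hence the sum of the two forms is positive definite.

On the boundary we have $N=1$, so the induced metric is $dz^2+q^2d\theta^2+g_{rd}$ with $z\in\bR/L\bZ$. Moreover,
\[
\partial_\nu N\geq-k(z),\qquad k=CL^{-3/2}+\sum_j\chi_j\max_{\partial X}|\partial_\nu N_j|,
\]
and $\int k\,dz<\frac\pi2$ for large $L$, by Proposition \ref{propW}(3). Choose the constant $k_0\geq\pi/L$ so that
\[
\tilde k(z)=k(z)+k(z+L/2)+k_0
\]
has integral $2\pi$. This positive function has period $L/2$. So it is the curvature of a closed, centrally symmetric, strictly convex plane curve of length $L$. Let $D$ be the disc bounded by this curve.

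The product $D\times(\bS^1,q^2d\theta^2)\times(\bS^2,g_{rd})$ has $\Ric\geq0$ and the same boundary metric as the mapping torus. The sum of the two second fundamental forms has $(e,e)$ entry at least $\pi/L$ and mixed entries $O(L^{-1})$. In the directions of the page it is bounded below independently of $L$. Hence it is positive definite for large $L$. A strictly convex disc has a strictly concave function vanishing on its boundary. So Lemma \ref{conf} makes $\Ric>0$ on the product and keeps this sum positive definite.

Finally, near the $z$-translate of $\overline U_j$ by $Ls_j$, our metric converges smoothly to $G_j$ as $L\to\infty$, and $G_j$ has $\Ric>0$ there. For large $L$ we may therefore cut off the term $L^{-3/2}v$, keeping $\Ric>0$, so that the metric equals $G_j$ on this copy of $U_j$. Now smooth all the gluings by Theorem \ref{glue}, and perform the surgeries of Proposition \ref{propW}(4).
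\end{proof}

\section{Manifolds with prescribed homology}\label{homology}

In this section we choose $\cP$, $\pi$ and the sets $I_j$, and we identify $M$. Until the proof of Theorem \ref{thmB}, every cap is $D^4$.

\begin{lemma}\label{pagehom}
The page $X$ is simply connected and spin, and
\[
H_2(X)=\Big\{\sum_{p\in\cP}c_pe_p:\ \sum_p c_p=0\Big\},
\]
where $e_p-e_{p'}$ is the sphere lying over an arc from $p'$ to $p$. With suitable orientations, the following hold.
\begin{enumerate}
\item $[S_j]=\sum_{p\in I_j}\sigma_pe_p$.
\item $(e_p-e_{p'})\cdot[S_j]=0$ if $p$ and $p'$ are both in $I_j$ or both outside $I_j$.
\item $M_0$ is simply connected and spin, and $H_2(M_0)$ is the quotient of $H_2(X)$ by the classes $e_{\pi(p)}-e_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take an embedded path through all the fixed points in the orbit space. Then $X$ is diffeomorphic to the preimage of a regular neighborhood of this path, which is a linear plumbing of spheres. This shows that $X$ is simply connected and gives the description of $H_2(X)$.

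Let $D_p\in H_2(X,\partial X)$ be the disc over an arc from the boundary to $p$. Near a fixed point, the discs over two different arcs meet like two complex lines in $\mathbb C^2$, with orientation given by $\sigma_p$. Hence
\[
\Big(\sum_{p'}c_{p'}e_{p'}\Big)\cdot D_p=\sigma_pc_p.
\]
It follows that the $D_p$ generate $H_2(X,\partial X)\cong\operatorname{Hom}(H_2(X),\bZ)$. The class $e_p-e_{p'}$ maps to $D_p-D_{p'}$, so its self-intersection is $\sigma_p+\sigma_{p'}$. This is even, so $X$ is spin. The sphere $S_j$ has intersection number $1$ with $D_p$ if $p\in I_j$, and $0$ otherwise. This proves (1) and (2).

By van Kampen's theorem $M_0$ is simply connected. Since $H_i(M_0,X)\cong H_{i-1}(X,\partial X)$, the exact sequence of the pair $(M_0,X)$ reads
\[
H_2(X,\partial X)\to H_2(X)\to H_2(M_0)\to H_1(X,\partial X)=0.
\]
Up to sign, the first map sends $D_p$ to $\varphi(D_p)-D_p=e_{\pi(p)}-e_p$. Finally, $X$ is spin, has trivial normal bundle, and carries all of $H_2(M_0)$. So $M_0$ is spin.
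\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Theorem \ref{class}, it is enough to realize $\bZ^r\oplus G\oplus G$, where $G=\bigoplus_{j=1}^l\bZ/m_j$. Put $m_j=1$ for $l<j\leq l+r$.

Let $\cP$ consist of points $p_0$ and $p_{j,i}$ with sign $+1$, and points $p_0'$ and $p'_{j,i}$ with sign $-1$, where $1\leq j\leq l+r$ and $1\leq i\leq m_j$. The permutation $\pi$ fixes $p_0$ and has a cycle $(p_{j,1},\dots,p_{j,m_j})$ for each $j$. It permutes all the negative points in a single cycle, in which $\pi(p'_{j,i})=p'_{j,i+1}$ for $i<m_j$. Let
\[
I_0=\{p_0,p_0'\},\qquad I_j=I_0\cup\{p_{j,i},p'_{j,i}:1\leq i\leq m_j\}\quad(1\leq j\leq l).
\]
By Propositions \ref{propW} and \ref{propB}, the resulting manifold $M$ has a metric with $\Ric>0$. It remains to identify $M$.

Put $y_0=e_{p_0}-e_{p_0'}$ and $y_{j,i}=e_{p_{j,i}}-e_{p'_{j,i}}$. By Lemma \ref{pagehom}, in $H_2(X)$ we have
\[
[S_0]=y_0,\qquad [S_j]=y_0+\sum_iy_{j,i}.
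\]
Also by that lemma, $H_2(M_0)$ is free with basis $y_0,y_{1,1},\dots,y_{l+r,1}$, and $[S_j]=y_0+m_jy_{j,1}$ in $H_2(M_0)$.

Let $W$ be the complement in $M_0$ of thin open tubular neighborhoods of the $S_j$. There is an exact sequence
\[
H_3(M_0)\to\bZ^{l+1}\to H_2(W)\to H_2(M_0)\to0.
\]
Here $\bZ^{l+1}$ is generated by the meridian spheres, and the first map records intersection numbers with the $S_j$. By Poincar\'e duality $H_3(M_0)\cong\operatorname{Hom}(H_2(M_0),\bZ)$, so the cokernel of the first map is isomorphic to $G$. Write $\bar y\in H_2(W)$ for the image of a class $y$ from the page $s=0$. Then
\[
H_2(W)\cong G\oplus\bZ\bar y_0\oplus\bZ\bar y_{1,1}\oplus\dots\oplus\bZ\bar y_{l+r,1}.
\]

When a class $y\in H_2(X)$ is slid through the page $s_j$, its image in $H_2(W)$ changes by $\pm y\cdot[S_j]$ times the $j$th meridian. By Lemma \ref{pagehom}(2), these intersection numbers vanish for $y_0$ and for every $y_{j,i}$. Hence the images of these classes are unchanged by sliding. Sliding once around the circle gives $\bar y_{j,i}=\bar y_{j,i+1}$ for $i<m_j$. So the parallel copy of $S_0$ has class $\bar y_0$, and the parallel copy of $S_j$ has class $\bar y_0+m_j\bar y_{j,1}$.

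The manifold $M$ is obtained from $W$ by gluing in copies of $D^3\times\bS^2$, which kill exactly these classes. Therefore
\[
H_2(M)\cong G\oplus G\oplus\bZ^r.
\]
The spheres $S_j$ have codimension three, so $W$ and $M$ are simply connected. The group $H_2(W)$ maps onto $H_2(M)$ and $W\subset M_0$ is spin, so $M$ is spin. Theorem \ref{class} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Theorems \ref{thmA} and \ref{class}, it remains to realize the pairs with
\[
H_2=(\bZ^r\oplus G\oplus G)\oplus\bZ,
\]
where $w_2$ vanishes on the first summand and is nonzero on the last. Repeat the construction above with the cap at $p_0$ replaced by $E$. By Propositions \ref{propW} and \ref{propB}, we obtain a manifold $M'$ with $\Ric>0$.

The caps at $p_0$ form a $U(2)$-bundle over the circle, and such a bundle is trivial. So $M'$ is obtained from $M$ by replacing $\bS^1\times D^4$ with $\bS^1\times E$. The complement of $\bS^1\times D^4$ in $M$ is simply connected and spin, and it has the same second homology as $M$. By van Kampen's theorem and the Mayer--Vietoris sequence, $M'$ is simply connected and $H_2(M')=H_2(M)\oplus\bZ$. The last summand is generated by the zero section of $E$. This sphere has self-intersection $\pm1$ in $E$, so $w_2$ is nonzero on it, while $w_2$ vanishes on $H_2(M)$. Thus $M'$ is the required manifold.
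\end{proof}

\end{document}
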